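\documentclass[11pt,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,cite}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\w}{\mathrm{w}}
\newcommand{\dface}{\delta_{\mathrm{face}}}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[thm]

\begin{document}
\title{The Exact Threshold for Uniform Sparse Recovery, With and Without Partial Support Information}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how many Gaussian measurements weighted $\ell_1$ minimization needs in order to recover \emph{all} signals consistent with given partial support information, when the sparsity is proportional to the dimension. The transition is sharp, and its location is given by a variational formula. With equal weights this is the strong threshold of $\ell_1$ minimization, or equivalently the neighborliness threshold of a randomly projected cross-polytope. We show that Donoho's bound on this threshold is never sharp where it is nontrivial. These results follow from a form of Gordon's escape theorem that is exact for a large class of nonconvex sets. The same theorem gives the limit of the lower restricted isometry constant of a Gaussian matrix.
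\end{abstract}

\section{Introduction}

A signal $x\in\R^N$ with $k$ nonzero entries can be reconstructed from $n<N$ linear measurements by $\ell_1$ minimization \cite{CRT,DonohoCS}. The guarantees that founded compressed sensing are \emph{uniform}: a single matrix $A$ works for every sparse signal. For a Gaussian matrix, $n$ must be of order $k\log(N/k)$. The basic quantitative question is to find the exact number. For one fixed signal the answer is the well-known weak threshold. For all signals at once, only bounds have been proved.

\subsection{Uniform recovery with prior support information}

Let $A$ have independent $\mathcal N(0,1)$ entries, and let $y=Ax+e$ with $\|e\|_2\le\epsilon\sqrt n$. When something is known about the support of $x$, one solves
\begin{equation}\label{eq:wl1}
\mathop{\rm minimize}_{z}\ \|z\|_{1,\w}:=\sum_j \w_j|z_j|\quad\text{subject to}\quad\|Az-y\|_2\le\epsilon\sqrt n ,
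\end{equation}
with smaller weights on the coordinates believed to be active. Friedlander, Mansour, Saab and Y{\i}lmaz \cite{FMSY} proved a uniform error bound for \eqref{eq:wl1} under a restricted isometry condition that weakens as the support estimate improves. Their condition is only sufficient. It does not tell how many measurements a support estimate saves, and they left the best choice of weights open. An exact answer for uniform recovery must include the case of no prior information.

\subsection{Previous Work}

For a fixed signal, failure means that $\ker A$ meets a convex cone. The threshold is then the statistical dimension of that cone \cite{Donoho06,Stojnic09,ALMT}. Weighted versions appear in \cite{KXAH,OKH}.

Uniform recovery involves a union of exponentially many convex cones. Donoho \cite{Donoho06}, building on Vershik and Sporyshev \cite{VS}, estimated the expected number of faces of the $\ell_1$ ball that are lost under $A$. The resulting curve is usually called the strong threshold, although it is a first-moment bound. Gordon's theorem \cite{Gordon} gives other bounds \cite{RV,Stojnic09}, and Mansour and Saab \cite{MS} applied it to \eqref{eq:wl1}. Stojnic \cite{Stojnic13} improved Gordon's bound using an exponential moment. To our knowledge, neither the existence of a limiting threshold nor its value had been established. For the restricted isometry constants there are likewise bounds in the proportional regime \cite{BCT,BT}, and sharp results for fixed $k$ \cite{DJPY}.

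Formulas of Parisi type have been expected for such problems. They arise from the replica method \cite{MPR,SK}, and Stojnic \cite{Stojnic23} derives multilevel formulas for bilinear min-max problems under stationarity conditions along an interpolation. The proofs of the classical Parisi formula \cite{Guerra,Talagrand,PanchenkoBook} use a Gaussian energy whose covariance is a convex function of the overlap. The energy $\|Ah\|_2^2$ is not Gaussian, and linearizing it gives a bipartite model, whose covariance is not convex. For such models Mourrat \cite{Mourrat} proved a one-sided bound, and Chen and Mourrat \cite{CM} showed that the limit, if it exists, is a critical value of an explicit functional.

\subsection{Contributions}

We find the exact threshold for uniform recovery by \eqref{eq:wl1}, for any finite number of support classes and any weights (Theorem~\ref{thm:main}). Above it an error bound of the form in \cite{FMSY} holds. Below it recovery fails even without noise. We also prove that the threshold is strictly smaller than the first-moment bound (Theorem~\ref{thm:strict}). Both results rest on Theorem~\ref{thm:escape}, which says that Gordon's inequality becomes an equality once the Gaussian width is replaced by a family of tilted widths.

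The main new observation is Lemma~\ref{lem:concave}. The effect of one measurement is a concave function of the overlap quantiles, and this replaces the missing convexity. We combine it with Guerra's interpolation \cite{Guerra}, the cavity scheme of Aizenman, Sims and Starr \cite{ASS}, and Panchenko's ultrametricity theorem \cite{PanchenkoUltra}. The idea of using ultrametricity inside an interpolation is taken from \cite{Mourrat}. The perturbation behind Theorem~\ref{thm:strict} is modeled on that of Auffinger, Chen and Zeng \cite{ACZ}.

Section~\ref{sec:overview} fixes the setting. Section~\ref{sec:results} states the results, and Section~\ref{sec:apps} gives two applications. The proofs are in Sections~\ref{sec:escape} and~\ref{sec:proofs}.

\section{Compressed Sensing Overview}\label{sec:overview}

Throughout, $N\to\infty$ and $n/N\to\delta\in(0,\infty)$, and $g$ denotes a standard Gaussian vector. An event holds \emph{with overwhelming probability} if it fails with probability at most $e^{-cN}$ for some $c>0$ and all large $N$. Let $\Sph_N=\{h\in\R^N:\|h\|_2^2=N\}$. For a nonempty compact $\cH\subset\Sph_N$, put
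\[
\cE(\cH)=\frac1N\min_{h\in\cH}\|Ah\|_2 .
\]
This is an $N^{-1/2}$-Lipschitz function of $A$. Its variance is therefore at most $1/N$, and it is within any fixed distance of its mean with overwhelming probability.

\begin{defn}\label{def:model}
A \emph{support model} consists of a deterministic partition $V_1,\dots,V_d$ of $\{1,\dots,N\}$ and integers $k_l$ such that $|V_l|/N\to p_l>0$ and $k_l/|V_l|\to\kappa_l\in(0,1)$. A set $S$ is \emph{admissible} if $|S\cap V_l|\le k_l$ for all $l$. The weights are $\w_j=\omega_l>0$ for $j\in V_l$.
\end{defn}

By the null space property \cite{FR,MS}, problem \eqref{eq:wl1} with $\epsilon=0$ recovers every signal with admissible support if and only if $\ker A$ misses
\begin{equation}\label{eq:HN}
\cH_N=\{h\in\Sph_N:\ \|h_S\|_{1,\w}\ge\|h_{S^c}\|_{1,\w}\text{ for some admissible }S\}.
\end{equation}
There are two classical ways to show that it does. The first is the following.

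\begin{thm}[Gordon \cite{Gordon}]
For any nonempty compact sets $\cH\subset\Sph_N$,
\[
\E\,\cE(\cH)\ge\sqrt\delta-\frac1N\E\max_{h\in\cH}\langle g,h\rangle-o(1).
\]
\end{thm}

The second is to count failures. A \emph{sign pattern} is a maximal admissible set with a choice of signs on it. Whether a signal with that support is recovered depends only on its pattern. Let $\dface$ be the infimum of those $\delta$ for which the expected number of unrecovered patterns tends to zero when $n=\lceil\delta N\rceil$. Donoho's theorem \cite{Donoho06} is proved by showing that this expectation vanishes, so it applies only when $\delta\ge\dface$.

\section{Uniform recovery with partial support estimation}\label{sec:results}

\subsection{The threshold for weighted $\ell_1$ minimization}

Let $\cG$ be the set of nondecreasing step functions $\gamma:[0,1)\to[0,\infty)$. Suppose $\gamma=\gamma_i$ on $[t_i,t_{i+1})$, where $0=t_0<\dots<t_K=1$. For a function $F$ on a Euclidean space, set $F_K=F$ and
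\begin{equation}\label{eq:rec}
F_i(z)=\frac1{\gamma_i}\log\E\exp\big(\gamma_iF_{i+1}(z+\sqrt{t_{i+1}-t_i}\,g)\big),\qquad \E_\gamma F:=F_0(0).
\end{equation}
A step with $\gamma_i=0$ is an ordinary expectation, so $\E_0F=\E F(g)$. Define
\begin{equation}\label{eq:W}
W(\gamma)=\inf_{\tau>0,\ \nu\ge0,\ \lambda_l\ge0}\Big\{\frac\tau2+\sum_{l=1}^dp_l\big(\lambda_l\kappa_l+\E_\gamma\varphi_l\big)\Big\},
\end{equation}
where, for $z\in\R$,
\[
\varphi_l(z)=\max\Big\{\frac{(|z|+\nu\omega_l)^2}{2\tau}-\lambda_l,\ \frac{(|z|-\nu\omega_l)_+^2}{2\tau}\Big\}.
\]
Finally, write $b_c(t)=c+\int_0^t\gamma$ and put
\begin{equation}\label{eq:dstar}
\delta(\gamma)=\sup_{c>0}\frac{2W(\gamma)-b_c(1)}{\int_0^1dt/b_c(t)},\qquad\delta^*=\inf_{\gamma\in\cG}\delta(\gamma).
\end{equation}

\begin{thm}\label{thm:main}
For every support model, the following hold with overwhelming probability.

(i) If $\delta>\delta^*$, then for all $x\in\R^N$, all $\|e\|_2\le\epsilon\sqrt n$ and all admissible $S$, every solution $x^*$ of \eqref{eq:wl1} obeys
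\begin{equation}\label{eq:stable}
\|x^*-x\|_2\le C_0\,\epsilon+C_1N^{-1/2}\|x_{S^c}\|_{1,\w},
\end{equation}
where $C_0$ and $C_1$ depend only on $\delta$ and on the $p_l,\kappa_l,\omega_l$.

(ii) If $\delta<\delta^*$, then some signal with admissible support is not the unique solution of \eqref{eq:wl1} with $\epsilon=0$.
\end{thm}

\begin{rem}
In \cite{FMSY} the signal has $k$ significant entries. The estimate $\widetilde T$ has size $\rho k$, accuracy $\alpha$ and weight $\omega$. If $k/N\to\kappa$ and $\widetilde T$ is chosen independently of $A$, this is the model with $V_1=\widetilde T$ and
\[
(p_1,\kappa_1,\omega_1)=(\rho\kappa,\alpha,\omega),\qquad(p_2,\kappa_2,\omega_2)=\Big(1-\rho\kappa,\ \frac{(1-\alpha\rho)\kappa}{1-\rho\kappa},\ 1\Big).
\]
When $S$ indexes the $k$ largest entries of $x$, the quantity $\|x_{S^c}\|_{1,\w}$ is the compressibility term of \cite{FMSY}.
\end{rem}

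\begin{rem}
The weights enter \eqref{eq:W} only through the products $\nu_l=\nu\omega_l$. Letting the $\nu_l$ vary independently therefore gives the best threshold over all weights. Any near-minimizer gives near-optimal weights $\omega_l\propto\nu_l$.
\end{rem}

\begin{rem}
If $\omega_1=0$, projecting out the columns in $V_1$ leaves a Gaussian problem with $n-|V_1|$ rows. The threshold is then $p_1+(1-p_1)\delta'$, where $\delta'$ is the threshold of the model formed by the other classes.
\end{rem}

\subsection{An exact escape theorem}

Define the \emph{tilted width} of $\cH\subset\Sph_N$, and a tilted analogue of $\sqrt\delta$, by
\begin{equation}\label{eq:L}
W_\cH(\gamma)=\frac1N\E_\gamma\max_{h\in\cH}\langle h,\cdot\rangle,\qquad
L_\delta(\gamma)=\min_{c>0}\frac12\Big(b_c(1)+\delta\int_0^1\frac{dt}{b_c(t)}\Big).
\end{equation}

\begin{defn}
A sequence $\cH_N\subset\Sph_N$ is \emph{extensive, with width $W$}, if $W_{\cH_N}\to W$ pointwise on $\cG$ and the following holds. For every $\varepsilon>0$, every large $M$ and every $N\ge N_0(M,\varepsilon)$, the cone generated by $\cH_N$ contains $\cH_M^J\times\{0\}$ up to a permutation of coordinates, where $J=\lfloor(1-\varepsilon)N/M\rfloor$.
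\end{defn}

\begin{thm}\label{thm:escape}
Let $\cH_N\subset\Sph_N$ be any nonempty compact sets.

(i) For every $\gamma\in\cG$, we have $\E\,\cE(\cH_N)\ge L_\delta(\gamma)-W_{\cH_N}(\gamma)-o(1)$.

(ii) If the sequence is extensive with width $W$, then
\[
\lim_{N\to\infty}\E\,\cE(\cH_N)=\sup_{\gamma\in\cG}\big(L_\delta(\gamma)-W(\gamma)\big)_+ .
\]
\end{thm}

\subsection{Comparison to the classical bounds}

The choice $\gamma=0$ in Theorem~\ref{thm:escape}(i) is Gordon's theorem, and $\delta(0)=W(0)^2$. Constant $\gamma$ gives bounds of the type in \cite{Stojnic13}. No finite number of steps is enough.

\begin{thm}\label{thm:strict}
Consider any support model.

(i) If $\gamma\in\cG$ and $\delta(\gamma)<1$, then $\delta^*<\delta(\gamma)$.

(ii) If $\dface<1$, then $\delta^*<\dface$.
\end{thm}

We do not evaluate \eqref{eq:dstar} numerically, and we make no claim about the size of these gaps.

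\section{Applications}\label{sec:apps}

\subsection{Neighborly polytopes}

The symmetric convex hull of the columns of $A$ is \emph{centrally $k$-neighborly} if it has $2N$ vertices and any $k$ of them, no two antipodal, span a face. This is equivalent to $\ell_1$ recovery of all $k$-sparse vectors \cite{Donoho06}. Let $\delta^*(\kappa)$ be given by \eqref{eq:dstar} with $d=1$ and $\kappa_1=\kappa$.

\begin{cor}
Let $k/N\to\kappa\in(0,1)$. With overwhelming probability, the polytope is centrally $k$-neighborly if $\delta>\delta^*(\kappa)$, and it is not if $\delta<\delta^*(\kappa)$.
\end{cor}

If $\dface<1$, there is thus an interval of $\delta$ in which the polytope is neighborly with overwhelming probability, although the expected number of lost faces does not tend to zero.

\subsection{Restricted isometry constants}

\begin{cor}\label{cor:rip}
If $k/N\to\kappa\in(0,1)$, then in probability
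\[
\min_{\|u\|_0\le k,\ \|u\|_2=1}\frac{\|Au\|_2}{\sqrt N}\ \longrightarrow\ \sup_{\gamma\in\cG,\ \tau>0,\ \lambda\ge0}\Big(L_\delta(\gamma)-\frac\tau2-\lambda\kappa-\E_\gamma\Big[\Big(\frac{z^2}{2\tau}-\lambda\Big)_+\Big]\Big)_+ .
\]
\end{cor}

Our method does not give the upper restricted isometry constant, because Lemma~\ref{lem:concave} depends on the sign of the energy.

\section{Proof of Theorem \ref{thm:escape}}\label{sec:escape}

For a finite set $\cH\subset\Sph_N$ and $\beta>0$, we estimate $\E\log Z(\cH)$, where
\[
Z(\cH)=\sum_{h\in\cH}\exp\Big(-\frac\beta2\sum_{i=1}^nG_i(h)^2\Big),\qquad G_i(h)=\frac{(Ah)_i}{\sqrt N},
\]
and then let $\beta\to\infty$. Each $G_i$ is a Gaussian field with covariance $R(h,h')=\langle h,h'\rangle/N$. Given a random probability measure, $\langle\cdot\rangle$ denotes the average over independent samples $h^1,h^2,\dots$ from it, and $R_{ll'}=R(h^l,h^{l'})$.

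\subsection{Elementary properties}

The operator $\E_\gamma$ is monotone, commutes with adding constants, and is additive over functions of disjoint coordinates. Applying the Gibbs variational principle at each step gives, for Lipschitz $F$,
\begin{equation}\label{eq:gibbs}
\E_\gamma F=\max_{\mathsf Q}\big\{\E_{\mathsf Q}F(\xi_0+\dots+\xi_{K-1})-\mathrm{Cost}(\mathsf Q)\big\}.
\end{equation}
Here $\mathsf Q$ is a law for the increments $\xi_i$. Its cost is the sum over $i$ of $1/\gamma_i$ times the mean relative entropy of $\xi_i$, given the past, with respect to $\mathcal N(0,(t_{i+1}-t_i)I)$; we set $0/0=0$. In particular, $\E_\gamma$ is convex in $F$.

If $F$ is $\Lambda$-Lipschitz, so is each $F_i$. By the Gaussian logarithmic Sobolev inequality, the derivative of \eqref{eq:rec} in $\gamma_i$ lies in $[0,\Lambda^2(t_{i+1}-t_i)/2]$. Hence
\begin{equation}\label{eq:lip}
|\E_\gamma F-\E_{\gamma'}F|\le\frac{\Lambda^2}2\int_0^1|\gamma-\gamma'|,\qquad|W_\cH(\gamma)-W_\cH(\gamma')|\le\frac12\int_0^1|\gamma-\gamma'| .
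\end{equation}

The minimum defining $L_\delta(\gamma)$ is attained at the unique $b=b_c$ with $\delta\int_0^1b^{-2}=1$. We call $b$ the \emph{optimal path}. Since $\int b^{-1}\le\delta^{-1/2}$, for $\delta<\delta'$ we have
\begin{equation}\label{eq:Ldelta}
0<L_{\delta'}(\gamma)-L_\delta(\gamma)\le(\delta'-\delta)/(2\sqrt\delta).
\end{equation}

\subsection{Two facts from spin glass theory}

Call a distribution function $\zeta$ on $[0,1]$ \emph{simple} if $\zeta=m_i$ on $[q_i,q_{i+1})$, where $0=q_0<\dots<q_K=1$ and $0<m_0<\dots<m_{K-1}<1$. Let $(v_\iota)_{\iota\in\mathbb N^K}$ be the Ruelle probability cascade with parameters $m_i$, and let $\iota\wedge\iota'$ be the length of the common prefix of two leaves. For samples $\iota^l$ from the cascade, $q_{\iota^1\wedge\iota^2}$ has distribution function $\zeta$. Let $\cR(\zeta)$ be the law of the array $(q_{\iota^l\wedge\iota^{l'}})$.

\smallskip
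\noindent\textbf{Fact A} (\cite{BS,PT}, \cite[Chapters 2 and 4]{PanchenkoBook}). Let $(Y_\iota)$ be an independent Gaussian branching random walk whose coordinates are i.i.d.\ with covariance $\chi_{\iota\wedge\iota'}$, where $0=\chi_0\le\dots\le\chi_K$. Let $U_K$ be continuous, with $-C(1+\|y\|^2)\le U_K(y)\le C(1+\|y\|)$, and put
\[
U_i(y)=m_i^{-1}\log\E\exp\big(m_iU_{i+1}(y+\sqrt{\chi_{i+1}-\chi_i}\,g)\big).
\]
Then $\log\sum_\iota v_\iota e^{U_K(Y_\iota)}$ has mean $U_0(0)$, and its variance is bounded in terms of the $m_i$ alone. After a relabeling of the tree, the normalized weights $v_\iota e^{U_K(Y_\iota)}$ have the law of $(v_\iota)$ and are independent of the walk. The walk becomes a branching Markov chain whose Gaussian steps are reweighted by $e^{m_i(U_{i+1}-U_i)}$.

\smallskip
For $\mathbf u\in[1,2]^{\mathbb N}$, let $\Xi_{N,\mathbf u}$ be an independent centered Gaussian field on $\Sph_N$ with covariance $N^{2/3}\sum_{p\ge1}4^{-p}u_p^2R^p$. Adding it to an exponent changes the expected log-partition function by $O(N^{2/3})$. We give $[1,2]^{\mathbb N}$ the uniform product measure.

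\smallskip
\noindent\textbf{Fact B} (\cite{PanchenkoUltra}, \cite[Chapter 2 and Section 3.2]{PanchenkoBook}). The map $\zeta\mapsto\cR(\zeta)$ extends continuously, for weak convergence, to all distribution functions on $[0,1]$. Let $H_N$ be random functions on finite subsets of $\Sph_N$. Suppose that $\log\sum_he^{H_N(h)+\Xi_{N,\mathbf u}(h)}$ has variance $O(N)$, uniformly over $\mathbf u\in[0,3]^{\mathbb N}$. Then there are sets $\mathcal U_N\subset[1,2]^{\mathbb N}$, of measure tending to one, with the following property. For any $\mathbf u_N\in\mathcal U_N$, every subsequential limit law of $(R_{ll'})$ under the measure proportional to $e^{H_N+\Xi_{N,\mathbf u_N}}$ equals $\cR(\zeta)$ for some $\zeta$.

\smallskip
Fact B combines the Ghirlanda--Guerra identities with positivity and ultrametricity. Its proof uses nothing about the configurations except $R(h,h)=1$.

\subsection{The effect of one measurement}

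For a distribution function $\zeta$ on $[0,1]$, define
\[
D(r)=1+\beta\int_r^1\zeta,\qquad\Phi(\zeta)=-\frac\beta2\int_0^1\frac{dr}{D(r)},\qquad\pi_\zeta(r)=\beta^2\int_0^{r_+}D^{-2}.
\]
These depend continuously on $\zeta\in L^1$, uniformly in $r$.

\begin{lem}\label{lem:row}
Let $\zeta$ be simple, and let $G$ be a scalar field on its cascade with covariance $q_{\iota\wedge\iota'}$. Then $\E\log\sum_\iota v_\iota e^{-\beta G_\iota^2/2}=\Phi(\zeta)$. For samples from the reweighted cascade,
\[
\E\big[\beta^2G_{\iota^1}G_{\iota^2}\mid\iota^1\wedge\iota^2=i\big]=\pi_\zeta(q_i),\qquad\E\,\beta^2G_{\iota^1}^2=\pi_\zeta(1).
\]
If the cascade is reweighted by several independent such fields, their sampled values are independent given $\iota^1\wedge\iota^2$.
\end{lem}

\begin{proof}
Write $D_i=D(q_i)$, so that $D_i-D_{i+1}=\beta m_i(q_{i+1}-q_i)$. Gaussian integration in Fact A gives
\[
U_i(y)=-\frac{\beta y^2}{2D_i}-\sum_{j=i}^{K-1}\frac1{2m_j}\log\frac{D_j}{D_{j+1}},
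\]
and $U_0(0)=\Phi(\zeta)$. The reweighted step from $y$ is normal, with mean $yD_{i+1}/D_i$ and variance $(q_{i+1}-q_i)D_{i+1}/D_i$. The position divided by $D_i$ is therefore a martingale whose increments have variance $(q_{i+1}-q_i)/(D_iD_{i+1})=\int_{q_i}^{q_{i+1}}D^{-2}$. Since $D_K=1$, the two formulas follow. For several fields each $U_i$ is a sum over the fields, so the reweighted steps are independent.
\end{proof}

\begin{lem}\label{lem:concave}
Let $\zeta$ and $\tilde\zeta$ be distribution functions on $[0,1]$, with quantile functions $q$ and $\tilde q$. Then
\[
\Phi(\tilde\zeta)\le\Phi(\zeta)-\frac12\int_0^1\pi_\zeta(q(u))\,\big(\tilde q(u)-q(u)\big)\,du .
\]
\end{lem}

\begin{proof}
By approximation we may assume that both are simple. Allowing repeated $q_i$, we may also assume that they have the same levels $m_i$. Put $c_i=1/m_{i-1}-1/m_i>0$ for $1\le i<K$. Summation by parts gives
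\[
-2\Phi=\frac{\log D_0}{m_0}-\sum_ic_i\log D_i,\qquad\beta=\frac{D_0}{m_0}-\sum_ic_iD_i-\frac1{m_{K-1}} .
\]
Move linearly from $(q_i)$ to $(\tilde q_i)$. Each $D_i$ moves linearly, and the second identity gives $\dot D_0=m_0\sum_ic_i\dot D_i$. Since $1\le D_i\le D_0$,
\[
-2\ddot\Phi=\sum_ic_i\frac{\dot D_i^2}{D_i^2}-\frac{\dot D_0^2}{m_0D_0^2}\ge\frac1{D_0^2}\Big(\sum_ic_i\dot D_i^2-m_0\Big(\sum_ic_i\dot D_i\Big)^2\Big)\ge0 .
\]
The last step is the Cauchy--Schwarz inequality together with $m_0\sum_ic_i\le1$. Thus $\Phi$ is concave along the segment. Its first variation with respect to $\zeta(r)$ is $\pi_\zeta(r)/2$, so $\partial\Phi/\partial q_i=-\frac12(m_i-m_{i-1})\pi_\zeta(q_i)$. The claim is the tangent line inequality.
\end{proof}

We also need a moment bound. Suppose a measure independent of a unit-variance Gaussian field $G$ is reweighted by $e^{-\beta G^2/2}$. This factor is decreasing in $G^2$, so it can only lower the average of $G^{2p}$. Hence
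\begin{equation}\label{eq:mom}
\E\langle G^{2p}\rangle\le(2p-1)!!\qquad\text{for all }p\ge1 .
\end{equation}

The next lemma is a variant of \cite[Theorem 1.3]{PanchenkoBook}. It transfers computations from cascades to general measures.

\begin{lem}\label{lem:cont}
Consider a sequence of random discrete probability measures with random covariance kernels $R$ and $Q$. Assume that $R(h,h)=1$ and $Q(h,h)\le\Lambda$, where $\E\Lambda^2$ is bounded. Given these, let $G$ and $Y$ be independent centered Gaussian fields of fixed dimensions, with i.i.d.\ coordinates of covariances $R$ and $Q$. For a fixed finite set $B$ and a constant $c$, put
\[
U(h)=\log\sum_{\sigma\in B}e^{\langle\sigma,Y(h)\rangle}+c\,Q(h,h)-\frac\beta2\|G(h)\|_2^2 .
\]
If the array $(R_{ll'},Q_{ll'})$ converges in law, then $\E\log\langle e^U\rangle$ converges. So does the law of $(R_{ll'},G(h^l))$ under the measure reweighted by $e^{-\beta\|G\|_2^2/2}$. The limits depend only on the limit law of the array.
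\end{lem}

\begin{proof}
Replace the measure by the empirical measure of $T$ samples. For fixed $T$, the average $\langle e^U\rangle$ and the reweighted averages of bounded continuous functions are continuous functions of a finite array and of finitely many Gaussian variables. They therefore converge in law.

On $\{\Lambda\le\Lambda_0\}$, the variable $e^U$ has bounded second moment. The replacement thus changes each numerator and denominator by $O(T^{-1/2})$ in $L^2$, uniformly along the sequence. The denominators are bounded away from zero in probability, because $\langle e^U\rangle\ge e^{\langle U\rangle}$, and similarly for the reweighting factor. This gives convergence in law for the original measures.

Finally, the bounds $\log\langle e^U\rangle\ge\langle U\rangle$ and $\E[\langle e^U\rangle\mid\Lambda]\le e^{C(1+\Lambda)}$ show that $\log\langle e^U\rangle$ is bounded in $L^2$. Its mean therefore converges.
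\end{proof}

For a simple $\zeta$, let $(Y_\iota)$ be a field in $\R^N$ whose coordinates are i.i.d.\ with covariance $\pi_\zeta(q_{\iota\wedge\iota'})$. For a finite $\cH\subset\Sph_N$, define
\[
\cP_\cH(\zeta)=\frac1N\E\log\sum_\iota v_\iota\sum_{h\in\cH}e^{\sqrt\delta\langle Y_\iota,h\rangle}-\frac{\delta\beta}2\int_0^1\big(1+D^{-1}-D^{-2}\big).
\]

\subsection{The upper bound on the partition function}

\begin{prop}\label{prop:upper}
For any finite sets $\cH=\cH_N\subset\Sph_N$ and any simple $\zeta$, we have $\frac1N\E\log Z(\cH)\le\cP_\cH(\zeta)+o(1)$.
\end{prop}

\begin{proof}
Write $\pi=\pi_\zeta$. For $s\in[0,1]$, let $n_s$ be Poisson with mean $s\delta N$, and put
\[
f(s)=\E\log\sum_{\iota,h}v_\iota\exp\Big(-\frac\beta2\sum_{i\le n_s}G_i(h)^2+\sqrt{(1-s)\delta}\,\langle Y_\iota,h\rangle+\Xi_{N,\mathbf u}(h)\Big).
\]
By Jensen's inequality, an extra row changes the mean by at most $\beta/2$. Hence $f(1)=\E\log Z(\cH)+o(N)$. Also, $f(0)/N$ is the first term of $\cP_\cH(\zeta)$ up to $o(1)$. Differentiating the Poisson law and integrating by parts in $Y$ gives
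\[
\frac{f'(s)}{\delta N}=\E\log\big\langle e^{-\beta G^2/2}\big\rangle-\frac12\pi(1)+\frac12\E\big\langle R_{12}\,\pi(q_{\iota^1\wedge\iota^2})\big\rangle,
\]
where $G$ is a fresh row. This expression is bounded uniformly in $s$, $N$ and $\mathbf u$.

We check that Fact B applies to the marginal law of $h$. The cascade and $Y$ contribute $O(1)$ to the variance of the logarithm, by Fact A. The rows contribute $O(N)$, by the Gaussian Poincar\'e inequality, since the gradient in $A$ has norm at most $\beta\|A\|$. The perturbation and $n_s$ contribute $O(N^{2/3})$ and $O(N)$.

Fix $s$ and $\mathbf u_N\in\mathcal U_N$, and pass to a subsequence on which the overlap array converges to $\cR(\tilde\zeta)$. Approximate $\tilde\zeta$ by simple functions. Lemmas~\ref{lem:row} and~\ref{lem:cont} show that the first term tends to $\Phi(\tilde\zeta)$.

By Fact A, $q_{\iota^1\wedge\iota^2}$ still has distribution function $\zeta$. As $\pi$ is increasing, the rearrangement inequality bounds the limit superior of the last term by $\frac12\int\tilde q\,\pi(q)$. Lemma~\ref{lem:concave} now gives
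\[
\limsup\frac{f'(s)}{\delta N}\le\Phi(\zeta)-\frac12\Big(\pi(1)-\int r\pi(r)\,d\zeta(r)\Big).
\]
Using $\beta\zeta=-D'$, we find that the expression in parentheses equals
\[
\int_0^1\zeta\pi+\int_0^1r\zeta\pi'=\beta\int_0^1\frac{D-1}{D^2}+\beta\Big(1-\int_0^1\frac1D\Big)=\beta\Big(1-\int_0^1D^{-2}\Big).
\]
The bound is therefore $-\frac\beta2\int(1+D^{-1}-D^{-2})$. Average over $\mathbf u$ and integrate over $s$, using Fatou's lemma.
\end{proof}

\subsection{The lower bound on the partition function}

\begin{prop}\label{prop:lower}
Let $B\subset\Sph_M$ be finite, and let $\delta M$ be an integer. With $N=JM$ and $n=\delta N$,
\[
\liminf_{J\to\infty}\frac1N\E\log Z(B^J)\ge\inf_{\zeta\ \mathrm{simple}}\cP_B(\zeta).
\]
\end{prop}

\begin{proof}
Let $f_J(\mathbf u)$ be $\E\log Z(B^J)$ with $\Xi_{N,\mathbf u}$ added to the exponent, and let $\langle\cdot\rangle$ be the corresponding average. It suffices to show that the mean over $\mathbf u$ of $f_{J+1}-f_J$ has limit inferior at least $M\inf\cP_B$.

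\emph{Adding one block.} Write a point of $B^{J+1}$ as $(h,\sigma)$, and write the larger matrix as $\left(\begin{smallmatrix}A&A_1\\A_2&A_3\end{smallmatrix}\right)$. The covariances of $\Xi_{N+M,\mathbf u}(h,\sigma)$ and $\Xi_{N,\mathbf u}(h)$ differ by $O(N^{-1/3})$. By Gaussian interpolation, we may exchange them at a cost of $o(1)$. Next,
\[
\frac{\|Ah+A_1\sigma\|_2^2}{N+M}=\frac{\|Ah\|_2^2}N-\frac{M\|Ah\|_2^2}{N^2}+\frac2N\langle A_1^TAh,\sigma\rangle+\delta M+O(N^{-1/2}),
\]
where the supremum of the error over $(h,\sigma)$ has the stated order in $L^1$. With $G(h)=A_2h/\sqrt N\in\R^{\delta M}$, we have in the same sense
\[
\frac{\|A_2h+A_3\sigma\|_2^2}{N+M}\le(1+N^{-1/2})\|G(h)\|_2^2+O(N^{-1/2}).
\]
By Jensen's inequality and \eqref{eq:mom}, dropping $N^{-1/2}\|G\|_2^2$ also costs $o(1)$.

Put $Y(h)=-\beta A_1^TAh/N$. Given $A$, its $M$ coordinates are i.i.d.\ Gaussian fields with covariance
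\[
Q(h,h')=\frac{\beta^2}N\sum_{i=1}^nG_i(h)G_i(h'),\qquad Q(h,h)\le\frac{\beta^2\|A\|^2}N .
\]
We obtain, uniformly in $\mathbf u$,
\begin{equation}\label{eq:cavity}
f_{J+1}-f_J\ge\E\log\langle e^U\rangle-\frac{\beta\delta M}2-o(1),
\end{equation}
where $U$ is as in Lemma~\ref{lem:cont} with $c=M/(2\beta)$. The right side is bounded below by Jensen's inequality. We may therefore ignore a set of $\mathbf u$ of vanishing measure.

\emph{Identifying $Q$.} Apply Fact B to the system with rows $1$ and $2$ deleted. Take $\mathbf u_N\in\mathcal U_N$ and a subsequence on which its overlap array converges to $\cR(\zeta)$. Choose simple $\zeta_j\to\zeta$. Restoring the two rows is the reweighting of Lemma~\ref{lem:cont}. Consequently the law of $(R_{ll'},G_1(h^l),G_2(h^l))$ under $\E\langle\cdot\rangle$ has the same limit as it has for the reweighted cascades of the $\zeta_j$.

By Fact A, the overlap array of the full system also converges to $\cR(\zeta)$. By Lemma~\ref{lem:row}, with uniform integrability supplied by \eqref{eq:mom},
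\[
\E\Big\langle\prod_{i=1}^2\big(\beta^2G_i(h^1)G_i(h^l)-\pi_\zeta(R_{1l})\big)\Big\rangle\to0\qquad\text{for }l=1,2 .
\]
By symmetry among the rows, the left side equals $\E\langle(Q_{1l}/\delta-\pi_\zeta(R_{1l}))^2\rangle+O(1/n)$. Hence the array $(R,Q)$, including its diagonal, converges to $(R,\delta\pi_\zeta(R))$ with $R\sim\cR(\zeta)$.

\emph{Evaluating the increment.} The cascades of the $\zeta_j$, with the kernels $Q=\delta\pi_{\zeta_j}(R)$, have the same limiting array. On such a cascade, Fact A shows that the contributions of the independent fields add. So the right side of \eqref{eq:cavity}, without the error term, equals
\[
\E\log\sum_\iota v_\iota\sum_{\sigma\in B}e^{\sqrt\delta\langle Y_\iota,\sigma\rangle}+\delta M\Phi(\zeta_j)+\frac{\delta M}{2\beta}\pi_{\zeta_j}(1)-\frac{\beta\delta M}2=M\cP_B(\zeta_j).
\]
Lemma~\ref{lem:cont} completes the proof.
\end{proof}

\subsection{Passing to the minimum}

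Given a simple $\zeta$, change variables by
\[
\theta^2=\delta\int_0^1D^{-2},\qquad t=\frac\delta{\theta^2}\int_0^rD^{-2},\qquad\gamma(t)=\theta\beta\zeta(r),\qquad b(t)=\frac\delta{\theta D(r)} .
\]
Then $b'=\gamma$ and $\delta\int_0^1b^{-2}dt=1$, so $b$ is the optimal path. It follows that $\theta L_\delta(\gamma)=\frac\delta2(1+\int D^{-1})$. Also $\theta\, b(1)=\delta$ and $\gamma\le\beta\sqrt\delta$.

The field $\sqrt\delta\,Y$ has covariance $\beta^2\theta^2t$. Compare the sum over $h$ in $\cP_\cH$ with its largest term and use Fact A. This gives
\begin{equation}\label{eq:change}
0\le\frac{\cP_\cH(\zeta)}\beta-\Big[\frac{\theta^2}2-\theta\big(L_\delta(\gamma)-W_\cH(\gamma)\big)\Big]\le\frac{\log|\cH|}{\beta N}.
\end{equation}
Conversely, every strictly positive $\gamma\in\cG$ arises in this way for all large $\beta$. Indeed, take its optimal path $b$, and set $\theta=\delta/b(1)$, $r=\delta\int_0^tb^{-2}$ and $\zeta(r)=\gamma(t)/(\theta\beta)$.

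\begin{proof}[Proof of Theorem~\ref{thm:escape}(i)]
We claim that for every $\gamma\in\cG$ and $\theta>0$,
\begin{equation}\label{eq:quad}
\tfrac12\E\,\cE(\cH_N)^2\ge\theta\big(L_\delta(\gamma)-W_{\cH_N}(\gamma)\big)-\tfrac12\theta^2-o(1).
\end{equation}
Part (i) follows by optimizing $\theta$ along subsequences on which $W_{\cH_N}(\gamma)$ converges. Let $b$ be the optimal path of $\gamma$.

\emph{Case $\theta b(1)=\delta$.} By continuity we may assume $\gamma>0$. Let $\cH'\subset\cH_N$ be an $\eta\sqrt N$-net with at most $(3/\eta)^N$ points. Then
\[
W_{\cH'}\le W_{\cH_N},\qquad\cE(\cH')\le\cE(\cH_N)+\frac{\eta\|A\|}{\sqrt N},\qquad\log Z(\cH')\ge-\frac{\beta N}2\cE(\cH')^2 .
\]
Apply Proposition~\ref{prop:upper} and \eqref{eq:change}. Then let $\beta\to\infty$ and $\eta\to0$.

\emph{Case $\theta b(1)<\delta$.} Let $\Delta=\delta/\theta-b(1)$, and add $(\Delta/s)\mathbf 1_{[1-s,1)}$ to $\gamma$. As $s\to0$, the endpoint of the optimal path tends to $\delta/\theta$, and $L_\delta$ increases by $\Delta/2+o(1)$. By \eqref{eq:lip}, the width increases by at most $\Delta/2$. The first case gives \eqref{eq:quad}.

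\emph{Case $\theta b(1)>\delta$.} For $s\in(0,1]$, let $\bar b$ be the path $b_c$ with $\delta\int_0^{s^2}\bar b^{-2}=1$. The value $\bar b(s^2)$ is continuous in $s$ and tends to zero with $s$. Choose $s$ so that $\theta\bar b(s^2)=\delta$. The function $\bar\gamma(t)=s\gamma(s^2t)$ has optimal path $\bar b(s^2t)/s$, so the pair $(\bar\gamma,s\theta)$ falls under the first case. Moreover,
\[
L_\delta(\gamma)\le sL_\delta(\bar\gamma)+\frac12\int_{s^2}^1\gamma+\frac\theta2(1-s^2),\qquad W_{\cH_N}(\gamma)\ge sW_{\cH_N}(\bar\gamma)+\frac12\int_{s^2}^1\gamma .
\]
For the first inequality, use $\bar b$ in \eqref{eq:L} and note that $\bar b\ge\delta/\theta$ on $[s^2,1]$. For the second, keep $h$ fixed after time $s^2$ in \eqref{eq:rec} and rescale $[0,s^2]$. Thus \eqref{eq:quad} for $(\bar\gamma,s\theta)$ implies it for $(\gamma,\theta)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:escape}(ii)]
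Only the upper bound remains. Fix a small $\varepsilon>0$, a rational $\delta'$ with $\delta/(1-\varepsilon)<\delta'<\delta/(1-2\varepsilon)$, and $\beta>1$. Let $M$ be large with $\delta'M$ an integer. Let $B\subset\cH_M$ be a $\beta^{-2}\sqrt M$-net with at most $(3\beta^2)^M$ points.

By extensivity, $\cH_N$ contains a rescaled copy of $B^J$, and $n\le\delta'JM$ for large $N$. Proposition~\ref{prop:lower} and \eqref{eq:change}, applied with $\delta'$, give
\[
\limsup_N\E\,\cE(\cH_N)^2\le\sup_{\gamma\le\beta\sqrt{\delta'}}\big(L_{\delta'}(\gamma)-W_B(\gamma)\big)_+^2+\frac{2\log(3\beta^2)}\beta .
\]

Let $F$ be the support function of $B$, and let $F^\circ(z)=\sqrt M\|z\|_2$. The support function of $\cH_M$ is at most $F+\beta^{-2}F^\circ$. Convexity of $\E_\gamma$, the bound $\E_\gamma F\ge0$, and \eqref{eq:lip} give
\[
W_{\cH_M}(\gamma)\le W_B(\gamma)+\frac{\E_\gamma(F+F^\circ)}{\beta^2M}\le W_B(\gamma)+\frac{2+2\beta\sqrt{\delta'}}{\beta^2}.
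\]
The set $\{\gamma\in\cG:\gamma\le\beta\sqrt{\delta'}\}$ is totally bounded in $L^1$. By \eqref{eq:lip}, $W_{\cH_M}\to W$ uniformly on it. Let $M\to\infty$, then $\beta\to\infty$, and finally $\varepsilon\to0$, using \eqref{eq:Ldelta}.
\end{proof}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:strict}}\label{sec:proofs}

From now on, $\cH_N$ is the set \eqref{eq:HN}.

\subsection{Computing the width}

Lagrange multipliers play the same role here as in \cite{PanchenkoVector}.

\begin{lem}\label{lem:width}
The sequence $\cH_N$ is extensive with width \eqref{eq:W}, and the infimum in \eqref{eq:W} is attained.
\end{lem}

\begin{proof}
For large $M$ and $N$, the class sizes and sparsities of $J=\lfloor(1-\varepsilon)N/M\rfloor$ blocks of size $M$ fit within those at size $N$. Summing the inequalities in \eqref{eq:HN} over the blocks gives the required inclusion.

Next, note that
\[
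\varphi_l(z)=\sup_{a\ge0,\ s\in\{0,1\}}\Big\{a|z|-\frac\tau2a^2+\nu\omega_l(2s-1)a-\lambda_ls\Big\}.
\]
Thus every $h\in\cH_N$ satisfies
\[
\langle h,z\rangle\le\frac{\tau N}2+\sum_l\lambda_lk_l+\sum_l\sum_{j\in V_l}\varphi_l(z_j).
\]
Additivity of $\E_\gamma$ gives $\limsup W_{\cH_N}(\gamma)\le W(\gamma)$.

For the converse, define a \emph{strategy} to consist, for each $l$, of a law $\mathsf Q_l$ of finite cost for scalar increments with sum $z$, a bounded function $a_l(z)\ge0$, and a function $s_l(z)\in\{0,1\}$. Write $\E_l$ for expectation under $\mathsf Q_l$. The payoff of the strategy is $\sum_lp_l(\E_l\,a_l|z|-\mathrm{Cost}(\mathsf Q_l))$, and its constraint values are
\[
\frac12\Big(\sum_lp_l\E_la_l^2-1\Big),\qquad\sum_lp_l\omega_l\E_l(1-2s_l)a_l,\qquad p_l(\E_ls_l-\kappa_l)\quad(1\le l\le d).
\]
Extend these linearly to finite mixtures of strategies. All constraint values are negative if $a_l=s_l$ is the indicator of a set of small positive probability, so Slater's condition holds.

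By \eqref{eq:gibbs} and monotone convergence in the bound on $a_l$, the Lagrange dual function at $(\tau,\nu,\lambda)$ is the expression in braces in \eqref{eq:W}. It is infinite at $\tau=0$ and finite for large $\tau$. By Lagrange duality, the infimum $W(\gamma)$ is attained, and it equals the supremum of the payoff over mixtures with negative constraint values.

Given such a mixture, divide each $V_l$ among its strategies in the corresponding proportions, and use the product law in \eqref{eq:gibbs}. Put $h_j=a(z_j)\operatorname{sgn}z_j$ and $S=\{j:s(z_j)=1\}$, with the functions assigned to coordinate $j$. By the law of large numbers, with probability tending to one, $S$ is admissible, $\|h_S\|_{1,\w}\ge\|h_{S^c}\|_{1,\w}$ and $\|h\|_2^2\le N$. On that event the support function of $\cH_N$ at $z$ is at least $\langle h,z\rangle$. It is always nonnegative, and costs add over coordinates. Hence $\liminf W_{\cH_N}(\gamma)$ is at least the payoff.
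\end{proof}

The same proof applies to the $k$-sparse vectors in $\Sph_N$. One omits the second constraint and requires $a=0$ whenever $s=0$, which replaces $\varphi_l$ by $(z^2/(2\tau)-\lambda)_+$. With Theorem~\ref{thm:escape}, this proves Corollary~\ref{cor:rip}.

\subsection{Proof of Theorem \ref{thm:main}}

By \eqref{eq:dstar}, \eqref{eq:L} and \eqref{eq:Ldelta}, we have $\delta>\delta(\gamma)$ exactly when $L_\delta(\gamma)>W(\gamma)$. Theorem~\ref{thm:escape} and Lemma~\ref{lem:width} therefore show that $\lim\E\,\cE(\cH_N)$ is positive for $\delta>\delta^*$ and zero for $\delta<\delta^*$. Also $\delta^*\le W(0)^2\le1$. The statements about $A$ below hold with overwhelming probability.

(i) We have $\|Av\|_2\ge c\sqrt N\|v\|_2$ on the cone generated by $\cH_N$, and $\|A\|\le C\sqrt N$. We may enlarge $S$ to a maximal admissible set. The error $h=x^*-x$ satisfies
\[
\|Ah\|_2\le2\epsilon\sqrt n,\qquad\|h_{S^c}\|_{1,\w}\le\|h_S\|_{1,\w}+2\|x_{S^c}\|_{1,\w}.
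\]
Obtain $v$ from $h$ by increasing the modulus of each entry in $S$ by $2\|x_{S^c}\|_{1,\w}/\sum_{j\in S}\w_j$. Then $v$ lies in the cone, and $\|v-h\|_2\le C'N^{-1/2}\|x_{S^c}\|_{1,\w}$. Hence
\[
c\sqrt N\|v\|_2\le2\epsilon\sqrt n+C\sqrt N\|v-h\|_2,
\]
which gives \eqref{eq:stable}. Since recovery requires $n\ge\sum_lk_l$, this also shows that $\delta^*>0$.

(ii) Choose $\varepsilon>0$ with $\delta/(1-\varepsilon)<\delta^*$. Keep a fraction $1-\varepsilon$ of each $V_l$ and of each $k_l$. The smaller model has the same threshold. So for any fixed $\eta>0$ there are $h\in\Sph_N$ and $S'$ with
\[
\|Ah\|_2\le\eta N,\qquad|S'\cap V_l|\le(1-\varepsilon)k_l,\qquad\|h_{S'^c}\|_{1,\w}\le\tfrac12\|h\|_{1,\w}.
\]
In each class, add to $S'$ the $\lfloor\varepsilon k_l\rfloor$ largest remaining entries. The resulting set $S$ is admissible, and $\|h_{S^c}\|_{1,\w}\le\frac{1-\varepsilon'}2\|h\|_{1,\w}$ with $\varepsilon'=\frac\varepsilon2\min_l\kappa_l$.

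Let $v$ be the projection of $h$ onto $\ker A$. Since $\delta<1$, all $n$ singular values of $A$ are at least $c\sqrt N$. Hence $\|v-h\|_2\le C\eta\sqrt N$ and $\|v-h\|_{1,\w}\le C\eta N$. Kashin's theorem \cite{Kashin}, in its Gaussian form, gives $\|v\|_1\ge c\sqrt N\|v\|_2$ on $\ker A$. For small $\eta$ it follows that $\|h\|_{1,\w}\ge c'N$, that $v\ne0$, and that $\|v_{S^c}\|_{1,\w}<\frac12\|v\|_{1,\w}$. Thus $\ker A$ meets $\cH_N$. \qed

\subsection{Proof of Theorem \ref{thm:strict}}

(i) Let $\delta=\delta(\gamma)\in(0,1)$, so that $L_\delta(\gamma)=W(\gamma)$. Let $(\tau,\nu,\lambda)$ attain \eqref{eq:W}. Gaussian integration shows that $\E_\gamma[z^2/(2\tau)]$ is finite exactly when $\tau>\int_0^1\gamma$. Since
\[
\frac{z^2}{2\tau}-\lambda_l\le\varphi_l(z)\le\frac{z^2}{2\tau}+C(1+|z|),
\]
this strict inequality holds. It justifies the differentiations below.

We have $\nu>0$. Otherwise $\varphi_l=z^2/(2\tau)$, and so $W_{\Sph_N}(\gamma)\le W(\gamma)$. Theorem~\ref{thm:escape}(i) would then make $A$ injective at an aspect ratio in $(\delta,1)$, which is impossible. Because $\nu>0$, each $\varphi_l'$ has a jump. It occurs where the two branches cross, or at zero if they do not.

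Fix $l$, and let $F(t,z)$ be the value of the recursion \eqref{eq:rec} for $\varphi_l$ at time $t$. Let $X$ start at zero and have unit diffusion coefficient and drift $\gamma(t)F_z(t,X_t)$. Within a step of $\gamma$, its transition density from $(t,z)$ to $(t',z')$ is the Gaussian one multiplied by $e^{\gamma_i(F(t',z')-F(t,z))}$. Differentiating \eqref{eq:rec} gives
\[
F_z(t,X_t)=\E[\varphi_l'(X_1)\mid X_t],\qquad\partial_\tau\E_\gamma\varphi_l=\E\,\partial_\tau\varphi_l(X_1)=-\tfrac12\E\,\varphi_l'(X_1)^2 .
\]
Optimality of $\tau$ therefore means that $\sum_lp_l\E\,\varphi_l'(X_1)^2=1$.

For $t$ near $1$, the point $X_t$ lies within $\sqrt{1-t}$ of the jump with probability at least $c\sqrt{1-t}$. From there, $X_1$ lands on each side of the jump with probability bounded below. Since $\varphi_l'$ is monotone, the conditional variance of $\varphi_l'(X_1)$ is then bounded below. Consequently
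\[
\E F_z(t,X_t)^2\le\E\,\varphi_l'(X_1)^2-c'\sqrt{1-t}.
\]

Let $\gamma'=\gamma+\varepsilon\mathbf 1_{[1-s,1)}$, with $1-s$ in the last step of $\gamma$. By \eqref{eq:rec} and It\^o's formula, the derivative of $\E_{\gamma'}\varphi_l$ at $\varepsilon=0$ is $\frac12\int_{1-s}^1\E F_z(t,X_t)^2dt$. Keeping the multipliers fixed, we get
\[
W(\gamma')\le W(\gamma)+\varepsilon\big(s/2-c''s^{3/2}\big)+o(\varepsilon).
\]
Directly from \eqref{eq:L}, $L_\delta(\gamma')\ge L_\delta(\gamma)+\varepsilon(s/2-Cs^2)$ for small $\varepsilon$. Taking $s$ small and then $\varepsilon$ small gives $L_\delta(\gamma')>W(\gamma')$. Hence $\delta^*\le\delta(\gamma')<\delta(\gamma)$.

\smallskip
(ii) By (i), it suffices to find a constant function $\gamma$ with $\delta(\gamma)\le\dface$. Note that $\dface\ge\delta^*>0$.

We use conic integral geometry \cite{ALMT,MT}. To a closed convex cone $C\subset\R^M$ it associates a random variable $I_C\in\{0,\dots,M\}$, distributed according to the intrinsic volumes, with these properties:
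\begin{itemize}
\item The squared length of the projection $\Pi_Cg$ has the law of a chi-squared variable with $I_C$ degrees of freedom.
\item $\Prob(I_C=M)=\Prob(g\in C)$.
\item $I_{C\times C'}$ has the law of the independent sum $I_C+I_{C'}$.
\item If $C$ is not a subspace, the kernel of an $n\times M$ Gaussian matrix meets $C\setminus\{0\}$ with probability at least $\Prob(I_C>n)$.
\end{itemize}

There are $\mathcal M_N=e^{NH+o(N)}$ sign patterns, where $H>0$. A pattern is unrecovered exactly when $\ker A$ meets the corresponding cone away from zero. These cones cover $\cH_N$, and each is congruent to
\[
C_N=\Big\{h:\sum_{j\in S}\w_jh_j\ge\|h_{S^c}\|_{1,\w}\Big\}.
\]

Fix $\delta\in(\dface,1)$ and $\varepsilon>0$ with $(1-2\varepsilon)\delta>\dface$. Take $n=\lceil(1-2\varepsilon)\delta N\rceil$ and $J=\lfloor(1-\varepsilon)N/M\rfloor$. For large $M$ and $N$, the cone $C_N$ contains a copy of $C_M^J$, and $n<\delta JM$. The expected number of unrecovered patterns is eventually at most one. So a sum of $J$ independent copies of $I=I_{C_M}$ reaches $\delta JM$ with probability at most $1/\mathcal M_N\le e^{-JMH}$. By Cram\'er's theorem,
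\begin{equation}\label{eq:cramer}
\inf_{\mu\ge0}\log\E\,e^{\mu(I-\delta M)}\le-MH .
\end{equation}
We have $\Prob(g\in C_M)\ge e^{-CM}$, as one sees by requiring $g_j$ to exceed a large constant on $S$ and $|g_j|\le1$ elsewhere. Hence the infimum is attained at some $\mu\in[H,\,C/(1-\delta)]$.

Let $\gamma$ be the constant $\sqrt\delta(e^\mu-e^{-\mu})$, and put $a=1-e^{-2\mu}$. The optimal path runs from $\sqrt\delta e^{-\mu}$ to $\sqrt\delta e^\mu$, so $\gamma L_\delta(\gamma)=\gamma^2/(2a)+\mu\delta$. We also have
\[
\gamma\sqrt M\,\|\Pi_{C_M}g\|_2\le\frac{\gamma^2M}{2a}+\frac a2\|\Pi_{C_M}g\|_2^2,\qquad\E\,e^{a\|\Pi_{C_M}g\|_2^2/2}=\E\,e^{\mu I}.
\]
Summing over the patterns and using \eqref{eq:cramer}, we find
\[
\gamma MW_{\cH_M}(\gamma)\le\log\mathcal M_M+\frac{\gamma^2M}{2a}+\log\E\,e^{\mu I}\le\gamma ML_\delta(\gamma)+o(M).
\]
The constants $\gamma$ stay in a compact subset of $(0,\infty)$ as $M\to\infty$ and as $\delta\downarrow\dface$. Passing to limits with \eqref{eq:lip} gives a constant $\gamma$ with $W(\gamma)\le L_{\dface}(\gamma)$. That is, $\delta(\gamma)\le\dface$. \qed

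\end{document}
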